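\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
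\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\title[On the third Milnor $K$-group]{On the third Milnor $K$-group of
hyperelliptic curves over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be the function field of an elliptic or hyperelliptic curve over a
number field. The Milnor $K$-group $K^M_n(F)$ is shown to be torsion for
$n\ge 3$, as predicted by the conjecture of Bass and Tate.
\end{abstract}
\maketitle

\section{Introduction}
For a field $F$, let $K^M_n(F)$ be its $n$-th Milnor $K$-group. Let $\delta(F)$
be its Kronecker dimension, that is, the transcendence degree of $F$ over the
prime field, increased by one in characteristic zero. Bass and Tate asked
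whether $K^M_n(F)$ is torsion for $n>\delta(F)$ (\cite[Question, p.~390]{BT}).
The affirmative answer is known as the Bass--Tate conjecture. The function field
of a curve over a number field has Kronecker dimension two, and we prove the
conjecture for the following curves.

\begin{thm}\label{thm:main}
Let $C$ be a smooth projective geometrically connected curve over a number
field, with function field $F$. Suppose that over $\Qbar$ the curve $C$ is a
double cover of the projective line. Then $K^M_n(F)$ is torsion for every
$n\ge 3$.
\end{thm}

This covers all elliptic and all hyperelliptic curves. In
Section~\ref{sec:other} we extend it to some other curves, and we show that over
$\Qbar$ the groups are zero.

For number fields the conjecture is a theorem of Garland \cite{Ga1}, and the case
of genus zero follows by Milnor's exact sequence \cite[Theorem 2.3]{Mi}. The
content of Theorem~\ref{thm:main} is the case $n=3$, and we know of no curve of
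positive genus over a number field for which this was established before.
Hiranouchi and Sugiyama \cite{HS} describe the related higher Chow groups over
global fields up to a divisible part, which \'etale methods do not see. In
positive characteristic the conjecture is known to follow from the conjectures
of Tate and Beilinson (\cite{Ge}, \cite{Ka}). We assume no conjecture.

The main difficulty lies with the symbols $\{u,f,g\}$ in which $u$ is an
algebraic unit. On a curve $P_1(x_1)=P_2(x_2)$, a symbol
$\{r,x_1-\alpha,x_2-\beta\}$ can be expanded in two ways if $r$ is a function of
$P_1(x_1)$. We keep those of the resulting relations in which the values of $r$
are products of primes of a given size. This gives a finite linear system, which
we solve in Sections~\ref{sec:primes}--\ref{sec:max} by a maximum principle. The
reduction to such symbols is made in Section~\ref{sec:proof}.

Proving a vanishing statement by averaging in a finite system is in the spirit of
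Garland's method \cite{Ga2}. Applying the large sieve to a high power of a
character sum is Linnik's device \cite{Li}. Studying values of polynomials by
averaging over much larger coefficients is as in \cite{SS}. The reduction rests
on an identity of Bass and Tate and on Rumely's local-global principle.

We write $\cK_n(F)=K^M_n(F)\otimes\Q$, and all symbols are taken in these groups.
By the results of Garland and Milnor, $\cK_2(\Qbar)=0$ and $\cK_3(\Qbar(x))=0$.
For distinct constants $\alpha,\theta$, the Steinberg relation for
$(x-\theta)/(\alpha-\theta)$ reads
\begin{equation}\label{eq:St}
\{x-\theta,\,x-\alpha\}=\{\alpha-\theta,\,(x-\alpha)/(x-\theta)\}.
\end{equation}

\section{Products of prime elements of a number field}\label{sec:primes}
Let $k$ be a totally imaginary number field of degree $d$ with ring of integers
$\cO$, and let $k_\infty=k\otimes\R=\prod_\sigma\C$. We write $\N$ for the norm
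and $\varphi$ for Euler's function. We give $k_\infty$ the Haar measure $dt$ for
which $\cO$ has covolume one, and $k_\infty^\times$ the measure $dt/\N t$. The
volumes are denoted by $\vol$ and $\vol^\times$. Measures on finite sets are
signed, and they are compared in the total variation norm $\|\cdot\|$.

Fix $R>1$, $A_0>0$ and an integer $H\ge3$, and put
$\cD=\{t\in k_\infty : R^{-1}<|t_\sigma|<R \text{ for all }\sigma\}$. A real
parameter $T$ tends to infinity, and we put $\cL=\log T$ and $T_s=T^s$ for
$s=1,2$. Implied constants, and small constants $c>0$, may depend on all fixed
data. We cut $\cD$ into \emph{cells}, which are boxes with sides
$\asymp\cL^{-A_0}$ in the coordinates $\log|t_\sigma|$, $\arg t_\sigma$.

We use two known results. The first is Mitsui's theorem (\cite{Mit}; see
\cite[Theorem 1.2.1]{Kai}). There is $c_k>0$ with the following property. Let
$A$ be fixed, let $\N\ff\le\cL^A$, and let $B\subset k_\infty$ be a convex set at
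distance $O(T_s)$ from the origin. Then the sum of $\log\N\pi$ over the prime
elements $\pi\in B$ in a given invertible class modulo $\ff$ is
\[
\vol(B)/(c_k\varphi(\ff))+O(T_s^d e^{-c\sqrt{\cL}}).
\]
It applies to dilated cells by inclusion and exclusion. For a prime element
$\pi\in T_s\cD$ we put
\[
t_\pi=\pi/T_s,\qquad w(\pi)=c_s/\N\pi,\qquad c_s=c_k\,d\log T_s .
\]
The sum of the $w(\pi)$ with $t_\pi$ in a cell $B$ is then
$(1+o(1))\vol^\times(B)$.

The second is the large sieve \cite{Hu}. If the numbers $a_\nu$ are indexed by
the $\nu\in\cO$ in a cube of volume $X$, then
\[
\sum_{\N\ff\le Q}\ \sum_{\chi}\Big|\sum_\nu a_\nu\chi(\nu)\Big|^2
\ll (X+Q^2)\sum_\nu|a_\nu|^2,
\]
where $\chi$ runs over the primitive characters of $(\cO/\ff)^\times$.

From now on $\chi$ denotes a non-trivial primitive character whose conductor
$\ff_\chi$ has norm at most $T^H$. Let $m(\chi)$ be the largest absolute value of
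the mean of $\chi$ on the prime elements of $T_sB$, for $s=1,2$ and all cells
$B$.

\begin{lem}\label{lem:sieve}
We have $\sum_\chi m(\chi)^{2H}\le\cL^{O(1)}$. For fixed $A$ and
$\N\ff_\chi\le\cL^A$ we have $m(\chi)\ll e^{-c\sqrt\cL}$.
\end{lem}
\begin{proof}
The second claim follows from Mitsui's theorem. For the first, let $N$ be the
number of prime elements in $T_sB$, so that $N\ge T_s^d\cL^{-O(1)}$. The $H$-th
power of $\sum_\pi\chi(\pi)$ has bounded coefficients $a_\nu$ of sum $N^H$. They
are supported in a cube of volume $X\asymp T_s^{dH}\ge T^{2H}$. By the large
sieve, the $2H$-th powers of the absolute means add up to $O(X/N^H)$. There are
$\cL^{O(1)}$ cells, and the claim follows.
\end{proof}

A prime ideal $\fp$ with $\N\fp>T$ is \emph{exceptional} if
$\sum_{\fp\mid\ff_\chi}m(\chi)^{2H}>T^{-1/2}$. By the lemma there are at most
$T^{1/2}\cL^{O(1)}$ of them. Choose non-exceptional prime elements $\tau_s$ with
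$\tau_s/T_s\to1$. Let $\Pi_s$ be the set of non-exceptional prime elements in
$T_s\cD$ which are not associated with $\tau_s$. Each element of $\Pi_s$ has
$O(1)$ associates in $\Pi_s$, and $\Pi_1$ and $\Pi_2$ generate different ideals.
A non-zero ideal $\fq$ is \emph{regular} if
\[
\N\fq\le T^H\qquad\text{and}\qquad
\sum_{\ff_\chi\mid\fq}m(\chi)^{2H}\le\cL^{-1}.
\]

For a function $\phi$ on $(k_\infty^\times)^n$, let $\phi^{(i)}(t,v)$ be its
integral over the set where $t_i=t$ and $t_1\cdots t_n=v$.

\begin{lem}\label{lem:equi}
Let $n\ge 8H+3$ and let $\phi$ be a function of bounded Lipschitz norm supported
in $\overline{\cD}{}^n$. Let $\fq$ be regular, let $b\in(\cO/\fq)^\times$, and
let $B$ be a cube of side $\cL^{-A_0/2}$ whose centre $v$ lies in a fixed compact
subset of $k_\infty^\times$. Give each $(\pi_j)\in\Pi_s^n$ with
$\prod\pi_j\equiv b$ and $\prod t_{\pi_j}\in B$ the mass
\[
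\varphi(\fq)\,\vol^\times(B)^{-1}\phi(t_{\pi_1},\dots,t_{\pi_n})\prod w(\pi_j).
\]
The $i$-th marginal of this measure is within $o(1)$ of
$\pi\mapsto w(\pi)\phi^{(i)}(t_\pi,v)$. The tuples with two associated entries,
or with an entry in a given set of bounded size, contribute $o(1)$.
\end{lem}
\begin{proof}
Take a character modulo $\fq$ induced by $\chi$. Its mean on $\Pi_s\cap T_sB'$,
for a cell $B'$, is at most $m(\chi)+T^{-1/4}$ in absolute value. We have
\[
\sum_{\ff_\chi\mid\fq}(m(\chi)+T^{-1/4})^{8H}\ll\cL^{-1}+T^{-H}.
\]
Hence a product of $8H$ random primes from prescribed cells lies in any given
invertible class with probability $(1+o(1))/\varphi(\fq)$. Fix $n-8H$ of the
primes, among them $\pi_i$, and fix the cells of the others. The congruence then
has the effect of a factor $(1+o(1))/\varphi(\fq)$. Since the cells are much
smaller than $B$, what remains is a Riemann sum for the stated integral. For the
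last claim, put the entries concerned among the fixed ones.
\end{proof}

Put $\ell_0(t)=1$ and $\ell_\sigma(t)=\log|t_\sigma|$. We fix smooth functions
$f_j$ with compact support in $\cD$ such that
$\int f_j\ell_{j'}=\delta_{jj'}$, where $j$ and $j'$ run over $0$ and the places
$\sigma$.

\begin{lem}\label{lem:kernel}
For $n\ge6$ there is a smooth function $\phi_n$ with compact support in $\cD^n$
such that, for all $i$ and all $v\in\overline\cD\cdot\overline\cD$,
\[
\phi_n^{(i)}(t,v)=f_0(t)+\frac1n\sum_\sigma\ell_\sigma(v)f_\sigma(t).
\]
\end{lem}
\begin{proof}
Start from a symmetric smooth function whose integral over each of these fibres
$t_1\cdots t_n=v$ is $1$. The difference $K_v(t)$ of the two sides is orthogonal
to all $\ell_j$.

The domain $\cD$ is the product of a box and a torus. As $\int K_v=0$, we can
write $K_v=\sum\partial K_{v,\partial}$ with compact supports, where $\partial$
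runs over the coordinate vector fields. For radial $\partial$ we have
$\int K_{v,\partial}=0$, since $K_v\perp\ell_\sigma$. For angular $\partial$ we
achieve this by subtracting a function of the radii. So $K_v$ is a sum of terms
$\partial\partial'G_v$, with $G_v$ compactly supported and smooth in $v$.

Choose $\Psi$ with $\Psi^{(1)}(t,v)=G_v(t)$, and let subscripts indicate the
variable on which a vector field acts. The first marginal of
$(\partial_1-\partial_2)(\partial'_1-\partial'_3)\Psi$ is $\partial\partial'G_v$,
and the other marginals vanish. Thus the marginals can be corrected one at a
time.
\end{proof}

\section{Values of binary cubic forms}\label{sec:forms}
In this section and the next we fix $u\in\cO^\times$, distinct $a,a'\in\cO$, and
$P_1\in k(x)$ with $P_1(\infty)=\infty$. We assume that at $a$ and $a'$ the map
$P_1$ is unramified and takes values other than $1$ and $\infty$. Put $P_2=x^2$.
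Objects with the index $s$ are said to be on \emph{side} $s$.

Represent $P_s$ by a pair $\bP_s$ of coprime binary forms of degree $m_s$ over
$\cO$, with $\bP_2=(X^2,Y^2)$. Side $1$ has two \emph{types} $\iota=a,a'$, and we
assume that the entries of $\bP_1(\iota,1)$ generate a principal ideal
$(d_\iota)$. Side $2$ has one type, with $d_\iota=1$.

Fix an integer $W_0>0$ which does not divide $a-a'$ and is divisible by the
resultant of $\bP_1$. We take it so divisible that, for $\fp\mid W_0$, the vector
$d_\iota^{-1}\bP_1(\xi,1)$ is integral and has constant reduction on the disc
$|\xi-\iota|\le|W_0|$ of $\overline{k}_\fp$. Let $W$ be the product of $W_0$ and
the rational primes up to $\log\log\cL$. Choose a binary cubic form $\gamma_*$
over $\cO$ which is irreducible modulo each $\fp\mid W$. By a \emph{form} we mean
a binary cubic $\gamma$ over $\cO$ with $\gamma\equiv\gamma_*\pmod W$.

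The \emph{targets} are $a,a'$ on side $1$ and $\pm1$ on side $2$. Choose small
closed balls $\cX_s\subset k_\infty$, and let $\cX_s^+$ be the union of $\cX_s$
and the targets. We require, at each $\sigma$, that $P_s$ be finite and
unramified on $\cX_s^+$, and that $P_1(\cX_1^+)$ and $P_2(\cX_2^+)$ be disjoint.

The set $\cA_s$ of \emph{points} consists of the targets, which have level $e=0$,
and of the points of levels $e=1,2$. A point of level $e\ge1$ and type $\iota$ is
an $\alpha\in k\cap\cX_s$ such that $\tau_s^{3e}\alpha$ is an integer prime to
$\tau_s$ and, on side $1$, $\alpha\equiv\iota\pmod{W_0}$. The \emph{label} of a
point is $(\iota,e)$. It is \emph{generic} if $e\ge1$. We put
\[
z_\alpha=d_\iota^{-1}\tau_s^{3em_s}\bP_s(\alpha,1),\qquad
[\alpha,\beta]=\det(z_\alpha,z_\beta),\qquad r_\alpha=20H/s+9em_s .
\]
The vector $z_\alpha\in\cO^2$ is unimodular. We choose $H$, in terms of $d$ and
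$m_1$, so that the ideals \eqref{eq:q} below have norm at most $T^H$.

For a binary cubic $\rho$ over $k_\infty$ put
$\rho(\alpha)=d_\iota^{-3}\rho(\bP_s(\alpha,1))$. If $T^{-20H}\gamma\to\rho$, then
$T_s^{-r_\alpha}\gamma(z_\alpha)=\rho(\alpha)+o(1)$. We call $\rho$
\emph{separable} if each polynomial $\rho_\sigma(\bP_s(x,1))$ has $3m_s$ distinct
roots. Choose a small open set $\cG$ in the space of cubics with $\rho(1,0)=1$,
whose closure consists of separable cubics such that none of these polynomials
vanishes on $\cX_s^+$. Choose $R$ so that $u\in\cD$, and so that
$\rho(\alpha)\in\cD$ for all $\rho\in\cG$ and all points $\alpha$. Finally $A_0$
is taken large in terms of $H$ and $m_1$.

A \emph{flag} on side $s$ is a pair of an element $\pi\in\Pi_s$ and a class
$\bar\alpha\in\cO/\pi$. It is a \emph{root} of $\gamma$ if
$\gamma(\bP_s(\bar\alpha,1))=0$. A \emph{configuration} above $\alpha\in\cA_s$ is
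a tuple $\omega=(\alpha;\pi_1,\dots,\pi_{r_\alpha})$, where the $\pi_i\in\Pi_s$
are pairwise non-associated. Its flags are $\fx_i=(\pi_i,\alpha\bmod\pi_i)$, and
we put $t(\omega)=\prod t_{\pi_i}$. Let $\Omega_s(\gamma)$ be the set of
configurations with $\gamma(z_\alpha)=\prod\pi_i$. A pair $(\omega,\omega')$ is
\emph{compatible} if it lies in $\Omega_1(\gamma)\times\Omega_2(\gamma)$ for some
form $\gamma$. Such a form is primitive, as it takes two coprime values.

Let $\cC_s$ be the space of real functions on $\cA_s$ spanned by the level and by
the indicator functions of the types. Let $\cR_s(\rho)$ be spanned by $\cC_s$ and
the functions $\log|\alpha_\sigma-\theta|$, where $\theta$ is a root of
$\rho_\sigma(\bP_s(x,1))$. Let $\cV_s(\gamma)$ be the space of functions on
$\Omega_s(\gamma)$ of the shape
\begin{equation}\label{eq:V}
\omega\mapsto h(\alpha)+\sum_i V(\fx_i),
\end{equation}
where $h\in\cR_s(\gamma)$ and $V$ is any real function of flags.

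\begin{lem}\label{lem:hom}
Let $\gamma$ be a primitive form, $\theta\in\Qbar$ a root of
$\gamma(\bP_s(x,1))$, and $\psi:k(\theta)^\times\to\R$ a homomorphism. Then
$\omega\mapsto\psi(\alpha-\theta)$ belongs to $\cV_s(\gamma)$.
\end{lem}
\begin{proof}
By Dirichlet's unit theorem, $\psi$ is a possibly infinite linear combination of
the valuations and the archimedean logarithms of $k(\theta)$. The latter give
elements of $\cR_s(\gamma)$. Let $\ord$ be a valuation above $\fp$, normalized on
$k$.

Suppose $s=1$ and $\fp\mid W_0$. Since $\gamma$ has no rational zero modulo
$\fp$, the number $\theta$ lies in neither disc $|\xi-\iota|\le|W_0|$. So
$\ord(\alpha-\theta)$ depends only on the type.

Otherwise the binary form $\gamma\circ\bP_s$ is primitive at $\fp$. Write it as a
product of primitive linear forms over $\overline k_\fp$, and let
$\theta_2X-\theta_1Y$ be the one belonging to $\theta$. Let $n(\alpha)\ge0$ be the
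valuation of its value at $\tau_s^{3e}(\alpha,1)$. Then
\[
\ord(\alpha-\theta)=n(\alpha)-\ord(\theta_2)-3e\,\ord(\tau_s).
\]
We have $n(\alpha)=0$ unless $\fp=(\pi_i)$ for some $i$ and $\theta\equiv\alpha$.
In that case the value of $\gamma\circ\bP_s$ has valuation one. The roots
congruent to $\alpha$ are therefore those of an Eisenstein polynomial in
$x-\alpha$, and $n(\alpha)$ is the inverse of their number. It depends only on
the flag $\fx_i$.
\end{proof}

Let $\lambda$ be a generic label, and let $\fX$ be a set of at most two flags
with non-associated primes. The \emph{batch} $\cA(\lambda,\fX)$ is the set of
points with label $\lambda$ which lie in the classes given by $\fX$. Its
\emph{modulus} $\nu$ is the product of the primes of $\fX$, and
$t_\nu=\nu/T_s^{|\fX|}$. The numerators of its points are the elements prime to
$\tau_s$, in a ball of radius $\gg T_s^3$, of a class modulo $W_0\nu$ or $\nu$. So
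a batch is asymptotically equidistributed in $\cX_s$. If $|\fX|\le1$, the classes
modulo one more prime of $\Pi_s$ contain asymptotically equal parts of it.

\begin{lem}\label{lem:random}
\begin{enumerate}
\item Let $\alpha$ be random in a batch of modulus $\nu$ on side $s$, and let
$\beta$ be a point on either side. If $\ff$ is prime to $\tau_s\nu$ and
$\N\ff\le T^H$, then $\ff$ divides $[\alpha,\beta]$ with probability
$O(\N\ff^{-c})$.
\item Let $\alpha_0,\beta_0$ be points, and let $\alpha_1,\alpha_2$ be
independent random points in batches of moduli $\nu_1,\nu_2$. For each fixed $A$,
the ideal
\begin{equation}\label{eq:q}
\fq=\Big(W\nu_1\nu_2[\alpha_1,\alpha_2]
\prod_{i=1,2}[\alpha_i,\alpha_0][\alpha_i,\beta_0]\Big)
\end{equation}
is regular with probability $1-O(\cL^{-A})$. The mean over $\fq\ne0$ of
$\prod_{\fp\mid\fq,\,\fp\nmid W}(1+A/\N\fp)$ is $1+o(1)$.
\end{enumerate}
\end{lem}
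\begin{proof}
As a function of the numerator of $\alpha$, the determinant is given by a
polynomial of degree at most $m_s$ whose content is bounded away from $\tau_s$.
Modulo a divisor $\ff'$ of $\ff$ it has $O(\N\ff'^{\,1-c})$ roots, and $O(1)$
roots if $\ff'$ is prime. Each class modulo $\ff'$ has probability
$O(\N\ff'^{-1}+T^{-2})$. We can take $\ff'$ to be a prime of norm greater than
$T$, or to have norm between $\min(\N\ff,T)$ and $T^2$. This proves (1).

By (1) and the divisor bound, an ideal $\ff$ prime to $\tau_1\tau_2\nu_1\nu_2$
divides $\fq\neq0$ with probability $O(\N\ff^{-c})$. Also $\fq=0$ has probability
$O(T^{-2})$. Consider the mean of $\sum_{\ff_\chi\mid\fq}m(\chi)^{2H}$. The
conductors not prime to $\tau_1\tau_2\nu_1\nu_2$ contribute $O(T^{-1/2})$, since
these primes are not exceptional. By Lemma~\ref{lem:sieve}, the conductors of
norm at most $\cL^{A'}$ contribute $O(e^{-c\sqrt\cL})$, and the others contribute
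at most $\cL^{O(1)-cA'}$. As $A'$ is arbitrary, Markov's inequality gives the
first claim of (2). For the second, expand the product and use the same bound.
Every proper ideal prime to $W$ has norm tending to infinity.
\end{proof}

Let $(\omega_0,\omega'_0)$ be a compatible pair above $(\alpha_0,\beta_0)$,
depending on $T$. We say that a fixed cubic $\rho$ is \emph{adapted} to it if
$t(\omega_0)=\rho(\alpha_0)+o(1)$ and $t(\omega_0')=\rho(\beta_0)+o(1)$. Assume
this, and put $L(z)=\det(z,z_{\alpha_0})\det(z,z_{\beta_0})$. The forms $\gamma$
with $(\omega_0,\omega_0')\in\Omega_1(\gamma)\times\Omega_2(\gamma)$ are the
$\gamma_0+WLg$, where $\gamma_0$ is one of them and $g$ is any linear form over
$\cO$. The real affine space spanned by them contains a point
$T^{20H}(\rho+o(1))$. Let $\Gamma$ be the set of these forms within distance
$T^{20H}/\cL$ of this point.

Take a batch $\cA(\lambda,\fX)$ of modulus $\nu$, a function $\phi$ as in
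Lemma~\ref{lem:equi} with $n=r_\alpha-|\fX|$, and an index $i$. For $\alpha$ in
the batch, consider the factorizations $\gamma(z_\alpha)=\nu\pi_1\cdots\pi_n$ into
pairwise non-associated elements of $\Pi_s$. Give each of them the mass
\begin{equation}\label{eq:mass}
\frac{\varphi(W)}{\N W}\,c_s^{\,n}\,\phi(t_{\pi_1},\dots,t_{\pi_n}).
\end{equation}
Let $F_{\alpha,\gamma}$ be the $i$-th marginal. It is a measure on $\Pi_s$ of norm
$O(\cL^n)$. Let $F_\alpha$ be the measure
$\pi\mapsto w(\pi)\phi^{(i)}(t_\pi,\rho(\alpha)/t_\nu)$.

\begin{lem}\label{lem:pair}
Take two such sets of data, which either lie on different sides or have the same
set of flags. Let $\Gamma'$ be the set of $\gamma\in\Gamma$ having all these flags
as roots, and suppose that it is not empty. Then, uniformly in the data,
\[
\E_{\alpha_1,\alpha_2}\big\|\E_{\gamma\in\Gamma'}
F_{\alpha_1,\gamma}\otimes F_{\alpha_2,\gamma}
-F_{\alpha_1}\otimes F_{\alpha_2}\big\|=o(1).
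\]
The same holds with one factor in place of two.
\end{lem}
\begin{proof}
Let $r=\max r_\alpha$. We may discard a set of pairs $(\alpha_1,\alpha_2)$ of
probability $O(\cL^{-2r-1})$. So we assume that the ideal \eqref{eq:q} is
regular. We also assume that, at each $\sigma$, the images of
$\alpha_0,\beta_0,\alpha_1,\alpha_2$ under the maps $P_s$ are at distance at least
$\cL^{-2r-1}$ from each other.

Put $N_i=\gamma(z_{\alpha_i})/\nu_i$. The map $\gamma\mapsto(N_1,N_2)$ identifies
$\Gamma'$ with the intersection of an ellipsoid and a coset $\Xi$ of an
$\cO$-lattice containing $\fq\cO^2$. After $N_i$ is divided by the appropriate
power $T_s^n$, the ellipsoid lies within $o(1)$ of the point
$(\rho(\alpha_i)/t_{\nu_i})_i$ and contains a ball of radius $\gg\cL^{-6r-4}$.

Let $\fp\nmid W$. On $\Xi$ the residue of $N_i$ modulo $\fp$ is equidistributed or
constant. We claim that we may assume it is never identically zero.

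Suppose first that $\fp\nmid\nu_i$. If $N_i$ vanishes identically, then $\fp$ is
one of the $O(1)$ primes of $\omega_0$, of $\omega_0'$ or of the other batch, and
$z_{\alpha_i}$ is proportional modulo $\fp$ to the corresponding vector. These
$\alpha_i$ can be discarded by Lemma~\ref{lem:random}(1).

Suppose next that $\fp\mid\nu_i$. If $\fp\nmid L(z_{\alpha_i})$, changing $g$ by a
multiple of $\nu_1\nu_2$, or of $\nu_i$ if the flags are the same, changes $N_i$
modulo $\fp$. Otherwise $z_{\alpha_i}$ is proportional modulo $\fp$ to
$z_{\alpha_0}$, say. Then $\fp$ divides $\gamma(z_{\alpha_0})$ exactly once, it
does not divide $[\alpha_i,\beta_0]$, and the flag imposes no condition on $g$.
If $\fp^2\nmid[\alpha_i,\alpha_0]$, then $N_i$ is equidistributed. If
$\fp^2\mid[\alpha_i,\alpha_0]$, then $N_i$ is a unit at $\fp$. This proves the
claim.

At $\fp\mid W$ the $N_i$ are always units. Hence the proportion of the classes of
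$\Xi$ modulo $\fq$ which consist of two units is
\begin{equation}\label{eq:local}
\Big(\frac{\varphi(\fq)}{\N\fq}\frac{\N W}{\varphi(W)}\Big)^2
\prod_{\fp\mid\fq,\ \fp\nmid W}\big(1+O(1/\N\fp)\big).
\end{equation}
Another class contributes only if some $N_i$ is divisible by one of the $O(1)$
primes of $\Pi_1\cup\Pi_2$ dividing $\fq$. By the claim this has probability
$O(1/T)$.

Cover the ellipsoid by products of two cubes of side $\cL^{-A_0/2}$. Since $A_0$
is large, those meeting the boundary are negligible. By Lemma~\ref{lem:equi}, the
mean of $F_{\alpha_i,\gamma}$ over the $N_i$ in one cube and one invertible class
is
\[
\frac{\varphi(W)}{\N W}\frac{\N\fq}{\varphi(\fq)}\,(F_{\alpha_i}+o(1)).
\]
Multiply the two expressions by \eqref{eq:local}. The remaining product over
$\fp$ tends to $1$ in mean by Lemma~\ref{lem:random}(2). For one factor, omit the
conditions on $N_2$.
\end{proof}

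\section{Symbols with a unit entry}\label{sec:max}
A real function $M$ on the set of compatible pairs is called a \emph{solution} if
it has the shape
\begin{equation}\label{eq:shape}
M(\omega,\omega')=\kappa(\alpha,\beta)+\sum_iU(\pi_i,\alpha,\beta)
+\sum_jU'(\pi'_j,\alpha,\beta)
\end{equation}
and if, for every form $\gamma$, its restriction to
$\Omega_1(\gamma)\times\Omega_2(\gamma)$ lies in
$\cV_1(\gamma)\otimes\R^{\Omega_2(\gamma)}+\R^{\Omega_1(\gamma)}\otimes\cV_2(\gamma)$.

We obtain a solution from any single one of the following, the other terms being
zero:
\begin{itemize}
\item a function $U$ which depends on $\alpha$ only modulo $\pi$;
\item a function $U$ or $\kappa$ which lies in $\cC_2$ as a function of $\beta$;
\item the same with the two sides exchanged.
\end{itemize}
Sums of these are called \emph{trivial}. We shall show that there are no other
solutions.

Put $I_s=\cA_s\times(\Pi_s\sqcup\{*\})$. We regard a configuration $\omega$ also
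as the measure $\delta_{(\alpha,*)}+\sum\delta_{(\alpha,\pi_i)}$ on $I_s$. We
regard a triple $(\kappa,U,U')$ as an \emph{array}, that is, as a function on
$I_1\times I_2$ which vanishes on the entries containing two primes. Then
\eqref{eq:shape} is the value of the array on $\omega\otimes\omega'$.

A pair $(\alpha,\beta)$ is \emph{regular} if the ideal $(W[\alpha,\beta])$ is
regular. An entry above a regular pair is \emph{regular} if its primes do not
divide $[\alpha,\beta]$. The last condition holds for all entries occurring in a
compatible pair, because $\gamma(z_\alpha)$ and $\gamma(z_\beta)$ are coprime.
Define measures on $I_s$ by
\begin{align*}
E_j(\alpha)&=\sum_{\pi\in\Pi_s}w(\pi)f_j(t_\pi)\delta_{(\alpha,\pi)},\\
S(\alpha,v)&=\delta_{(\alpha,*)}+r_\alpha E_0(\alpha)
+\sum_\sigma\ell_\sigma(v)E_\sigma(\alpha),\\
D(\alpha,\pi)&=\delta_{(\alpha,\pi)}-\sum_j\ell_j(t_\pi)E_j(\alpha),
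\end{align*}
and put $S_\rho(\alpha)=S(\alpha,\rho(\alpha))$.

\begin{lem}\label{lem:regular}
Let $(\alpha,\beta)$ be regular.
\begin{enumerate}
\item Let $v,v'\in\cD$. Let $X$ be $S(\alpha,v)$ or $D(\alpha,\pi)$, and let $X'$
be $S(\beta,v')$ or $D(\beta,\pi')$, where $\pi,\pi'\nmid[\alpha,\beta]$. Then
$X\otimes X'$ is within $o(1)$ of a linear combination, with coefficients of
bounded absolute sum, of compatible pairs $\omega\otimes\omega'$ above
$(\alpha,\beta)$ with $t(\omega)=v+o(1)$ and $t(\omega')=v'+o(1)$.
\item Let $M$ have the shape \eqref{eq:shape}. Above $(\alpha,\beta)$ we can add
constants to $\kappa,U,U'$, without changing $M$, so that the regular entries
become $O(\max|M|)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\fq=(W[\alpha,\beta])$. The set of pairs $(\gamma(z_\alpha),\gamma(z_\beta))$
is stable under $\fq\cO^2$. It contains a pair $(b,b')$ of units modulo $\fq$, as
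we can take $\gamma$ irreducible modulo all $\fp\mid\fq$. So any two
configurations whose products are congruent to $b$ and $b'$ are compatible.
Lemma~\ref{lem:equi}, applied to $\phi_{r_\alpha}$, $b$ and $v$, gives a
combination of configurations within $o(1)$ of $S(\alpha,v)$. Fixing the first
prime to be $\pi$ and using $\phi_{r_\alpha-1}$, $b/\pi$ and $v/t_\pi$, we get
$S(\alpha,v)+D(\alpha,\pi)$. This proves (1).

For (2), set the irregular entries equal to zero, and choose the constants so
that $U$ vanishes on $E_0(\alpha)$ and $U'$ on $E_0(\beta)$. Let $N$ be the
largest absolute value of an entry above $(\alpha,\beta)$. The entries are
recovered with bounded coefficients from the values on the $X\otimes X'$. Hence
$N\ll\max|M|+o(N)$ by (1).
\end{proof}

We call $\rho$ \emph{admissible} if it is separable and if each $\cX_s$ has a
non-empty open subset on which $\rho(\alpha)\in\cD$ for all types. Let $\rho$ be
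admissible. Let $h_1=1,h_2,\dots$ be a basis of $\cR_s(\rho)$, made of a basis of
$\cC_s$ and the logarithms.

For a function $g$ of a generic label and an element of $\cX_s$, and a flag
$\fx$, put
\[
\langle g,f\rangle=\sum_\lambda\E_{\alpha\in\cA(\lambda,\emptyset)}g(\alpha)f(\alpha),
\qquad
\langle g,f\rangle_\fx=\sum_\lambda\E_{\alpha\in\cA(\lambda,\{\fx\})}g(\alpha)f(\alpha).
\]
The $h_l$ are linearly independent as functions of a generic label and an element
of the open subset above. So there are smooth $g_l$, compactly supported there,
with $\langle g_l,h_{l'}\rangle\to\delta_{ll'}$. For $\fx=(\pi,\bar\alpha)$ put
\[
\mu^l=\langle g_l,S_\rho\rangle,\qquad
\mu^\fx=\langle g_1,S_\rho+D(\cdot,\pi)\rangle_\fx .
\]
We define a linear operator $J$ on the measures on $I_s$ by
\[
J\delta_{(\alpha,*)}=\delta_{(\alpha,*)}-\sum_lh_l(\alpha)\mu^l,\qquad
J\delta_{(\alpha,\pi)}=\delta_{(\alpha,\pi)}-\mu^{(\pi,\,\alpha\bmod\pi)}+\mu^1 .
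\]

\begin{lem}\label{lem:key}
Let $M$ be a bounded solution, and let $M^\flat$ be a bounded array which
represents $M$ above the regular pairs. Let $(\omega_0,\omega_0')$ be a compatible
pair, and let $\rho$ be admissible and adapted to it. Then
\[
M(\omega_0,\omega_0')-M^\flat(\omega_0\otimes\omega_0')
+M^\flat(J\omega_0\otimes J\omega_0')=o(1).
\]
\end{lem}
\begin{proof}
Let $\gamma$ be random in $\Gamma$. We first realize $\mu^l$ and $\mu^\fx$ on
$\Omega_s(\gamma)$. Give the configurations above $\alpha$ the masses
\eqref{eq:mass} with $\nu=1$ and $\phi=\phi_{r_\alpha}$, and apply
$\langle g_l,\cdot\rangle$. This defines a measure $\mu^l_\gamma$. Give the
configurations whose first flag is $\fx=(\pi,\bar\alpha)$ the masses
\eqref{eq:mass} with $\nu=\pi$ and $\phi=\phi_{r_\alpha-1}$, and apply
$\langle g_1,\cdot\rangle_\fx$. This defines $\mu^\fx_\gamma$. Each of these
measures has a \emph{majorant}, defined with $|g|$ and $|\phi|$. The positions
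governed by $\phi$ are called \emph{free}. Put
\[
\mu_\gamma=\sum_lh_l(\alpha_0)\mu^l_\gamma+\sum_i(\mu^{\fx_i}_\gamma-\mu^1_\gamma),
\]
where the $\fx_i$ are the flags of $\omega_0$. Define $\mu'_\gamma$ from
$\omega_0'$ in the same way.

By Lemmas~\ref{lem:kernel} and~\ref{lem:pair}, the image on $I_1\times I_2$ of the
mean of $(\delta_{\omega_0}-\mu_\gamma)\otimes(\delta_{\omega'_0}-\mu'_\gamma)$ is
$J\omega_0\otimes J\omega_0'+o(1)$. Apart from the term
$\delta_{\omega_0}\otimes\delta_{\omega_0'}$, the part above irregular pairs has
norm $o(1)$, by Lemma~\ref{lem:random}(2). So we have to show that
\[
\E_\gamma M\big((\delta_{\omega_0}-\mu_\gamma)\otimes
(\delta_{\omega'_0}-\mu'_\gamma)\big)=o(1).
\]
By Lemma~\ref{lem:pair}, the total masses of the majorants have bounded mean and
variance $o(1)$. Hence they are bounded outside a set of probability $o(1)$, and
any such set of $\gamma$ can be ignored. Now $M$ vanishes on the tensor product
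of two measures annihilating $\cV_1(\gamma)$ and $\cV_2(\gamma)$. By symmetry it
suffices to prove the following.
\begin{quote}
With probability $1-o(1)$, the measure $\delta_{\omega_0}-\mu_\gamma$ is within
$o(1)$ of a measure on $\Omega_1(\gamma)$ which annihilates $\cV_1(\gamma)$.
\end{quote}

Let $\vartheta_\gamma$ be the measure giving each root $(\pi,\bar\alpha)$ of
$\gamma$ on side $1$ the mass $w(\pi)$. The number of roots above $\pi$ is at most
$3m_1$. Except for $O(1)$ primes its mean is $1+o(1)$, and these numbers are
asymptotically independent for two non-associated primes. Therefore
$\vartheta_\gamma(f_j\ell_{j'})\to\delta_{jj'}$ in probability.

Let $\mu$ be $\mu^l_\gamma$, $\mu^\fx_\gamma$ or a majorant. If a flag $\fx$ is
involved, we condition on its being a root. Fix a free position $i$, and let
$\fx'=(\pi',\bar\alpha')$ be a flag whose prime is not associated with that of
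$\fx$. The configurations with $i$-th flag $\fx'$ have mass zero unless $\fx'$ is
a root. If it is, their mass is $w(\pi')Y$. Here $Y$ is, up to factors $1+o(1)$
depending on the label, a weighted mean of total masses \eqref{eq:mass} over the
batches with the additional flag $\fx'$, with one variable of $\phi$ fixed at
$t_{\pi'}$. Lemma~\ref{lem:pair} gives the first two moments of $Y$, given that
$\fx'$ is a root. It shows that $\E|Y-K(t_{\pi'})|=o(1)$, where
\[
K(t)=\langle g,\phi^{(i)}(t,\rho(\cdot)/t_\nu)\rangle
\]
is formed with the data $g,\phi,\nu$ of $\mu$. Summing over $\fx'$, we find that
the expected distance between $K\vartheta_\gamma$ and the image of $\mu$ under the
$i$-th flag is $o(1)$. The function $K$ is bounded. Unless $\mu$ is a majorant, it
is a combination of the $f_j$ with bounded coefficients. By the same lemma,
$\mu^l_\gamma(h_{l'})\to\delta_{ll'}$ and $\mu^\fx_\gamma(h_{l'})\to\delta_{1l'}$
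in mean.

Let $\epsilon\to0$ slowly. Call a root $\fx$ \emph{good} if all these errors, for
$\mu^\fx_\gamma$ and its majorant, are at most $\epsilon$. By Markov's inequality
the following hold with probability $1-o(1)$:
\begin{itemize}
\item the flags of $\omega_0$ are good;
\item the roots which are not good have $\vartheta_\gamma$-mass at most
$\epsilon$;
\item the errors for the $\mu^l_\gamma$, for their majorants, and for the
$\vartheta_\gamma(f_j\ell_{j'})$ are at most $\epsilon$.
\end{itemize}
Fix such a $\gamma$. Let $\Omega^\circ\ni\omega_0$ be the set of configurations in
$\Omega_1(\gamma)$ whose flags are all good. The estimates for the majorants show
that restriction to $\Omega^\circ$ changes $\mu^l_\gamma$, and $\mu^\fx_\gamma$
for every good $\fx$, by $O(\epsilon)$. We make this restriction.

Let $\Phi$ be a function \eqref{eq:V} on $\Omega^\circ$, with $V$ defined on the
good roots. On $\Omega_1(\gamma)$ we have $\sum_i\ell_0(t_{\pi_i})=r_\alpha$ and
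$\sum_i\ell_\sigma(t_{\pi_i})=\log|\gamma(z_\alpha)_\sigma|-r_\alpha\log T$. These
functions belong to $\cR_1(\gamma)$. So we may move a combination of the $\ell_j$
from $V$ to $h$, and assume that $\vartheta_\gamma(f_jV)=0$ for all $j$. Since
$\rho$ is separable, $\cR_1(\gamma)$ has a basis which tends to $(h_l)$ uniformly
on the supports of the $g_l$ and at $\alpha_0$. Let $y_l$ be the coordinates of
$h$ in this basis, and put $N=\max|V|+\max|y_l|$. We obtain
\[
\mu^l_\gamma(\Phi)=y_l+o(N),\qquad
\mu^\fx_\gamma(\Phi)=V(\fx)+y_1+o(N)\quad\text{for all good }\fx.
\]
It follows that $N\ll\max_{\Omega^\circ}|\Phi|$, and that
$(\delta_{\omega_0}-\mu_\gamma)(\Phi)=o(N)$. Thus $\delta_{\omega_0}-\mu_\gamma$
is a functional of norm $o(1)$ on $\cV_1(\gamma)|_{\Omega^\circ}$ with its maximum
norm. By the Hahn--Banach theorem it agrees there with a measure on
$\Omega^\circ$ of norm $o(1)$. Subtracting this measure proves the claim.
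\end{proof}

In the next lemma we evaluate $\rho$, $\cC_s$ and $\cR_s(\rho)$ on arbitrary
labelled elements of $\cX_s^+$.

\begin{lem}\label{lem:logs}
Take a finite set of labelled elements of $\cX_s^+$ on each side, in which each
generic label occurs at least $3dm_s+5$ times. Suppose that at each $\sigma$ the
images of all these elements under the maps $P_s$ are distinct.
\begin{enumerate}
\item On these sets, $\bigcap_{\rho\in\cG}\cR_s(\rho)=\cC_s$.
\item Let $\kappa,U_\sigma,U'_\sigma$ be real matrices indexed by the two sets.
Suppose that for all $\rho\in\cG$ the matrix
\[
\Psi_\rho(\alpha,\beta)=\kappa(\alpha,\beta)
+\sum_\sigma U_\sigma(\alpha,\beta)\ell_\sigma(\rho(\alpha))
+\sum_\sigma U'_\sigma(\alpha,\beta)\ell_\sigma(\rho(\beta))
\]
is annihilated by $\cR_1(\rho)^\perp\otimes\cR_2(\rho)^\perp$. Then $U_\sigma$,
$U'_\sigma$ and $\kappa$ are annihilated by $1^\perp\otimes\cC_2^\perp$,
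$\cC_1^\perp\otimes1^\perp$ and $\cC_1^\perp\otimes\cC_2^\perp$, respectively.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L_s(\rho)$ be the matrix of the numbers $\log|\alpha_\sigma-\theta|$, with a
row for each $\alpha$ and a column for each $\sigma$ and $\theta$. We claim that
the entries of $L_1$ and $L_2$ are algebraically independent functions on $\cG$.

The roots of the $\rho_\sigma$ are independent variables, so it is enough to vary
one root $v$. Let $\theta(v)$ run over the branches of the $P_s^{-1}$. Given
$\alpha$ and $\theta$, continue analytically to $v=P_s(\alpha_\sigma)$ in such a
way that $\theta$ tends to $\alpha_\sigma$. Then $\alpha_\sigma-\theta$ vanishes,
while all the other differences stay finite and non-zero. So the differences are
multiplicatively independent modulo constants. By Ostrowski's theorem \cite{Os}
(a special case of \cite{Ax}), logarithms of such algebraic functions are
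algebraically independent. So are their real parts, as one sees by treating $v$
and $\bar v$ as independent variables. This proves the claim.

We have $\ell_\sigma(\rho(\alpha))=e_\sigma(\alpha)+\sum_\theta\log|\alpha_\sigma-\theta|$,
where $e_\sigma\in\cC_s$ does not depend on $\rho$. Thus $\Psi_\rho$ is an affine
function $\Psi(L_1,L_2)$. Consider the pairs of real matrices $(L_1,L_2)$ whose
columns are independent modulo $\cC_s$. On this set the hypothesis of (2) is a
Zariski closed condition, so by the claim it holds everywhere.

Fix $p\in\cC_1^\perp$ and $q\in\cC_2^\perp$. By continuity $p\otimes q$
annihilates $\Psi(L_1,L_2)$ whenever the columns of $L_1$ and $L_2$ are orthogonal
to $p$ and $q$, respectively. The linear part in one column gives
\[
\sum_\alpha p(\alpha)y(\alpha)\sum_\beta q(\beta)U_\sigma(\alpha,\beta)=0
\qquad\text{for all }y\perp p.
\]
We can choose $p$ without zero entries. Then the inner sum is independent of
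$\alpha$, which is the statement for $U_\sigma$. That for $U'_\sigma$ is
symmetric. It follows that $p\otimes q$ annihilates $U_\sigma e_\sigma$ and
$U'_\sigma e_\sigma$, and the constant part then gives the statement for $\kappa$.
In the same way, a vector lying in all $\cR_s(\rho)$ is annihilated by every
element of $\cC_s^\perp$, which proves (1).
\end{proof}

\begin{prop}\label{prop:trivial}
For all large $T$, every solution is trivial.
\end{prop}
\begin{proof}
Otherwise, along a sequence of values of $T$, there is a solution $M$ with
$\max|M|=1$ whose distance from the trivial solutions is $1$. By
Lemma~\ref{lem:regular}(2), it is represented above the regular pairs by a
bounded array $M^\flat$. Let $\rho\in\cG$. Then $J$ is bounded, and
Lemmas~\ref{lem:key} and~\ref{lem:regular}(1) give
\begin{equation}\label{eq:JJ}
M^\flat(JX\otimes JX')=o(1)
\end{equation}
for $X\in\{S_\rho(\alpha),D(\alpha,\pi)\}$ and
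$X'\in\{S_\rho(\beta),D(\beta,\pi')\}$, uniformly over the regular entries.

Fix a generic label $\lambda_0$ on each side. Define an operator $\mathsf Q$ on
measures by $\mathsf Q\delta_{(\alpha,*)}=0$ and by letting
$\mathsf Q\delta_{(\alpha,\pi)}$ be the mean of $D(\alpha',\pi)$ over the
$\alpha'\equiv\alpha\pmod\pi$ with label $\lambda_0$. The bounded array
\[
M_1=M^\flat\circ((1-\mathsf Q)\otimes(1-\mathsf Q))
\]
differs from $M^\flat$ by a trivial one, since $M^\flat$ vanishes on the entries
with two primes.

Call a measure $p$ on $I_s$ \emph{balanced} if it is some $D(\alpha,\pi)$, or if it
is a bounded combination $\sum p_iS_\rho(\alpha_i)$ of boundedly many terms with
$\sum p_ih_l(\alpha_i)=o(1)$ for all $l$. Then the moments
$\sum p(\alpha,\pi)\ell_j(t_\pi)$ are $o(1)$, because $r_\alpha$ and
$\ell_\sigma(\rho(\alpha))$ lie in $\cR_s(\rho)$. Since a batch with one flag is
equidistributed modulo a second prime, the image of
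$\mathsf Q\delta_{(\alpha,\pi)}$ on the set of flags is
\[
\delta_{(\pi,\,\alpha\bmod\pi)}-\sum_j\ell_j(t_\pi)\vartheta_j+o(1),
\]
with bounded measures $\vartheta_j$ independent of $\alpha$ and $\pi$. So for
balanced $p$ the image of $(1-\mathsf Q)p$ on flags is $o(1)$. Hence
$J(1-\mathsf Q)p=(1-\mathsf Q)p+o(1)$.

Let $p$ and $q$ be balanced on the two sides, and suppose that the entries formed
from their defining points and primes are regular. Then
$(1-\mathsf Q)p\otimes(1-\mathsf Q)q$ is a bounded combination of terms
$X\otimes X'$. The irregular terms have total weight $o(1)$, by
Lemma~\ref{lem:random} and because a non-zero determinant has $O(1)$ divisors in
$\Pi_s$. So \eqref{eq:JJ} gives
\begin{equation}\label{eq:bal}
M_1(p\otimes q)=o(1).
\end{equation}

Define bounded functions by
\begin{align*}
\kappa_1(\alpha,\beta)&=M_1(S(\alpha,1)\otimes S(\beta,1)),\\
U_\sigma(\alpha,\beta)&=M_1(E_\sigma(\alpha)\otimes\delta_{(\beta,*)}),\\
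\widetilde U(\pi,\alpha,\beta)&=M_1(D(\alpha,\pi)\otimes\delta_{(\beta,*)}),
\end{align*}
and define $U'_\sigma$ and $\widetilde U'$ symmetrically. The array
\begin{equation}\label{eq:new}
\Big(\kappa_1,\ \widetilde U+\sum U_\sigma\ell_\sigma(t_\pi),\
\widetilde U'+\sum U'_\sigma\ell_\sigma(t_{\pi'})\Big)
\end{equation}
gives the same function \eqref{eq:shape} as $M_1$. The value of $M_1$ on
$S_\rho(\alpha)\otimes S_\rho(\beta)$ is the matrix $\Psi_\rho$ of
Lemma~\ref{lem:logs}, formed with $\kappa_1$. Its value on
$D(\alpha,\pi)\otimes S_\rho(\beta)$ is $\widetilde U(\pi,\alpha,\beta)$.

Take any regular entry. Add to its two points $3dm_s+5$ random points of each
generic label on side $s$. By Lemma~\ref{lem:random}, the entries needed for
\eqref{eq:bal} are regular with probability $1-o(1)$. With probability as close to
$1$ as we like, the images of the points under the $P_s$ are separated by a fixed
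distance. Along any sequence of such choices we can pass to a subsequence on
which the points and the matrices converge. By \eqref{eq:bal},
Lemma~\ref{lem:logs} applies to the limit. So its conclusions hold for our finite
sets up to $o(1)$, and $\widetilde U(\pi,\alpha,\cdot)$ is within $o(1)$ of
$\cC_2$ on them.

Choose $c_\lambda\in\cC_s$, indexed by the generic labels, such that
$f=\sum_\lambda f(\lambda)c_\lambda$ for $f\in\cC_s$. For any $f$ put
$\mathsf C_sf=\sum_\lambda(\E_{\cA(\lambda,\emptyset)}f)c_\lambda$ and
$\mathsf E_sf=\E_{\cA(\lambda_0,\emptyset)}f$. If $\alpha_\lambda$ has label
$\lambda$, then $\delta_\alpha-\sum c_\lambda(\alpha)\delta_{\alpha_\lambda}$
annihilates $\cC_s$. Averaging over the random points, we find that
\[
(1-\mathsf C_1)(1-\mathsf C_2)\kappa_1,\qquad
(1-\mathsf E_1)(1-\mathsf C_2)U_\sigma,\qquad(1-\mathsf C_2)\widetilde U
\]
are $o(1)$ on the regular entries, and symmetrically for $U'_\sigma$ and
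$\widetilde U'$. So on these entries the array \eqref{eq:new} is within $o(1)$ of a
bounded trivial array. Consequently $M$ differs by a trivial solution from a
bounded solution $M_2$ which is represented, above the regular pairs, by an array
$M_2^\flat=o(1)$.

Take a compatible pair at which $|M_2|\ge1$. After passing to a subsequence, its
labels are constant, and its points and the products $t(\omega_0),t(\omega_0')$
converge. There is an admissible $\rho$ adapted to it. Indeed, a cubic can be
given the two limiting values and, at one more interior point of each $\cX_s$,
values close to those of an element of $\cG$. A general choice of these last two
values makes it separable. Lemma~\ref{lem:key} now gives
$M_2(\omega_0,\omega_0')=o(1)$, a contradiction.
\end{proof}

\begin{prop}\label{prop:unit}
Let $x_1,x_2$ be transcendental elements of a field containing $\Qbar$, with
$P(x_1)=x_2^2$ for some $P\in\Qbar(x)$. Let $a,a'$ be points of $\PP^1(\Qbar)$ at
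which $P$ is unramified and takes values other than $1$ and $\infty$. Let
$f\in\Qbar(x_1)$ have divisor $[a]-[a']$. Then for every algebraic unit $u$,
\[
\{u,\ f,\ (x_2-1)/(x_2+1)\}=0.
\]
\end{prop}
\begin{proof}
As $\cK_2(\Qbar)=0$, the symbol depends only on the divisor of $f$. After changing
the coordinate $x_1$ and choosing $k$ large, we are in the situation of
Section~\ref{sec:forms} with $P_1=P$. Take a linear form on $\cK_3$ with values in
$\Q$, and let $\Lambda(y,\alpha,\beta)$ be its value on
$\{y,x_1-\alpha,x_2-\beta\}$ for $y\in\Qbar^\times$.

For a form $\gamma$, put $r_s(x)=\gamma(P_s(x),1)$. Then $r=r_1(x_1)=r_2(x_2)$.
Expanding $\{r,x_1-\alpha,x_2-\beta\}$ by \eqref{eq:St}, once in $x_1$ and once in
$x_2$, we get
\[
\Lambda\Big(\frac{r_1(\alpha)}{r_2(\beta)},\alpha,\beta\Big)
=\sum_{\theta\in\Qbar}\ord_\theta(r_1)\Lambda(\alpha-\theta,\theta,\beta)
-\sum_{\theta\in\Qbar}\ord_\theta(r_2)\Lambda(\beta-\theta,\alpha,\theta).
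\]
The quotients $r_s(\alpha)/\gamma(z_\alpha)$ and the terms coming from the poles
do not depend on $\gamma$. Collect them in a function $\kappa(\alpha,\beta)$. By
Lemma~\ref{lem:hom}, this $\kappa$, with $U=\Lambda$ and $U'=-\Lambda$, defines a
solution. It is trivial for large $T$.

Apply Lemma~\ref{lem:regular}(2) to the difference between this array and a
trivial array defining the same function. Above a regular pair, it shows that
$\Lambda(\pi,\alpha,\beta)$ agrees with the $U$ of the trivial array, for
$\pi\nmid[\alpha,\beta]$, up to a term independent of $\pi$. Take $\pi$ with
$t_\pi$ close to $1$, so that $u\pi\in\Pi_1$, and subtract the entries at $u\pi$
and at $\pi$. Every function in $\cC_2$ takes the same value at $1$ and $-1$. Hence
\[
\Lambda(u,\alpha,1)-\Lambda(u,\alpha,-1)
\]
depends only on $\alpha$ modulo $\pi$, as long as the pairs $(\alpha,\pm1)$ are
regular and $\pi\nmid[\alpha,1]$.

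These conditions hold for $a$ and $a'$, by Lemma~\ref{lem:sieve}. Take two
non-associated primes $\pi,\pi^*$ as above. By Lemma~\ref{lem:random} there is a
point $\alpha$ with $(\alpha,\pm1)$ regular, $\alpha\equiv a\pmod\pi$ and
$\alpha\equiv a'\pmod{\pi^*}$. So the displayed number is the same for $a$ and
$a'$. Since the linear form was arbitrary, the symbol is zero.
\end{proof}

\section{Proof of Theorem 1.1}\label{sec:proof}
In this section $F_0=\Qbar(x)$, and $F$ is a quadratic extension of $F_0$. A bar
denotes its involution, and $\Zbar$ is the ring of all algebraic integers.

\begin{lem}\label{lem:U}
We have $\{u,a,b\}=0$ for all $u\in\Zbar^\times$, $a\in F_0^\times$ and
$b\in F^\times$.
\end{lem}
\begin{proof}
Since $\cK_3(F_0)=0$, we have $2\{u,a,b\}=\{u,a,b/\bar b\}$. If $b\ne\pm\bar b$,
put $y=(b-\bar b)/(b+\bar b)$. Then $P_b=y^2$ is a non-constant element of $F_0$,
and $b/\bar b=(1+y)/(1-y)$. By Proposition~\ref{prop:unit} there are unique
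elements $\psi_\alpha(b)\in\cK_3(F)$, almost all zero, such that
\[
\{u,a,b\}=\sum_{\alpha\in\PP^1(\Qbar)}\ord_\alpha(a)\,\psi_\alpha(b).
\]
They are additive in $b$ and vanish for $b\in F_0^\times$. Moreover
$\psi_\alpha(b)=0$ if $P_b$ is unramified at $\alpha$ and
$P_b(\alpha)\ne1,\infty$.

The last condition holds if $b$ is a unit with general $1$-jets at the points
above $\alpha$, and every unit there is a quotient of two such units. Choose a
point $Q$ above $\alpha$ and put $n_\alpha(b)=\ord_Q(b/\bar b)$. It follows that
$\psi_\alpha(b)=n_\alpha(b)e_\alpha$ for some $e_\alpha$, and that $\psi_\alpha=0$
at the branch points.

The symbol $\{u,1-y^2,b/\bar b\}$ comes from $\cK_3(\Qbar(y))=0$. If
$n_\alpha(b)\ne0$, then $\ord_\alpha(1-y^2)=|n_\alpha(b)|$. Hence
\[
\sum_\alpha n_\alpha(b)\,|n_\alpha(b)|\,e_\alpha=0.
\]
Let $\alpha$ be a point other than a branch point. Choose $b,b'$ with
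$n_\alpha(b)=n_\alpha(b')=1$ and $n_\beta(b)n_\beta(b')=0$ for all
$\beta\neq\alpha$. Subtracting the relations for $b$ and $b'$ from that for $bb'$
gives $2e_\alpha=0$.
\end{proof}

After translating and scaling $x$, we can write $F=F_0(w)$ with $w^2+w=q(x)$,
where $q\in x\Zbar[x]$ and $1+4q$ is square free. Put $t=1/x$,
$n=\lceil\deg q/2\rceil$ and $w'=t^nw$. This equation and
$w'^2+t^nw'=t^{2n}q(1/t)$ define a finite flat double cover
$X\to\PP^1_{\Zbar}$ with smooth generic fibre. Its branch locus $Z$ lies in the
$t$-chart, where it is given by a monic polynomial. So $Z$ is a non-empty finite
union of sections. Let $Y\subset X$ be the \'etale cover of $\PP^1_{\Zbar}\setminus Z$.

We use Rumely's theorem \cite{Ru}, in the form of \cite{MB}. It says that an
integral separated scheme of finite type over the ring of integers of a number
field has a $\Zbar$-point, provided that it surjects onto the base and has
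geometrically irreducible generic fibre. In particular, a polynomial over $\Zbar$
whose coefficients generate the unit ideal takes a unit value.

Let $\Sigma\subset\PP^1_{\Zbar}$ be a non-empty finite union of sections. Let
$O_\Sigma\subset F_0$ and $O'_\Sigma\subset F$ be the rings of functions which are
regular along $\Sigma$ and along its preimage in $X$. There is a section disjoint
from $\Sigma$. So each of the two rings is finite free over $\Zbar$ modulo an ideal
contained in its Jacobson radical. Taking norms, we obtain:
\begin{equation}\label{eq:LG}
\begin{minipage}{0.82\textwidth}
A polynomial over $O_\Sigma$ or $O'_\Sigma$ which is non-zero modulo every maximal
ideal takes a unit value.
\end{minipage}
\end{equation}
Hence invertible modules over these rings are free, and $O'_\Sigma$ has a basis
$1,w_\Sigma$ over $O_\Sigma$.

\begin{lem}\label{lem:BT}
Let $f,g\in O'_\Sigma$. Suppose that modulo each maximal ideal of $O_\Sigma$ some
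multiple of $f$ and some multiple of $g$ are linearly independent. Then $\{f,g\}$
is a linear combination of symbols $\{a,b\}$ with $a\in O_\Sigma^\times$ and
$b\in O_\Sigma'^\times\cup\{f,g\}$.
\end{lem}
\begin{proof}
Write $f=A+Bw_\Sigma$ and $g=A'+B'w_\Sigma$, and put $\Delta=AB'-A'B$. Then
$B'f-Bg=\Delta$. If $B,B',\Delta$ are units, the claim follows from the relation
$\{B'f/\Delta,Bg/\Delta\}=0$, as in \cite{BT}. In general, \eqref{eq:LG} provides
units $h,h'\in O'_\Sigma$ such that the four pairs $(fh,gh')$, $(fh,h')$,
$(h,gh')$ and $(h,h')$ are all of this kind. Indeed, each of the required
conditions is given by a polynomial in the coordinates of $h$ and $h'$ which is
non-zero modulo every maximal ideal.
\end{proof}

\begin{lem}\label{lem:gen}
The space $\cK_3(F)$ is spanned by the symbols $\{a,a',b\}$ with
$a,a'\in O_Z^\times$ and $b\in O_Z'^\times$.
\end{lem}
\begin{proof}
Let $A$ be the coordinate ring of the $t$-chart of $X$ over the integers of a
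large number field. We first show that $K_3(A)\to K_3(\mathrm{Frac}\,A)$ is
surjective after tensoring with $\Q$. Let $\widetilde X\to\Spec A$ be a resolution
(\cite{Lip}) which is an isomorphism over $\Spec A[1/N]$, for some $N>0$.

For a scheme $V$ of finite type over $\Z$ of dimension at most one, the group
$K'_2(V)$ is torsion. If $V$ lies over $\Z/N$, then $KH_3(V)$ is torsion as well.
Both statements follow from the theorems of Quillen \cite{Qu}, Harder \cite{Ha} and
Garland \cite{Ga1}, by localization and by cdh descent for $KH$ (\cite{Ci}). By
the first, $K_3(\widetilde X)\to K_3(\mathrm{Frac}\,A)$ is rationally surjective.
By the second and cdh descent, so is $KH_3(A)\to K_3(\widetilde X)$. Finally
$K_3(A)\otimes\Q=KH_3(A)\otimes\Q$, because $A\otimes\Q$ is regular and the groups
$NK_*$ commute with this localization (\cite{We}).

It follows that $K_3(O'_Z)\to K_3(F)$ is rationally surjective. By \eqref{eq:LG},
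the ring $O'_Z$ has many units, that is, any finitely many surjective linear forms
take unit values at a common vector. For such rings there is a natural map
$K_3\to K_3^M$, whose composite with $K_3^M\to K_3$ is multiplication by $\pm2$
(\cite{Gu}; see \cite{NS} for local rings). Therefore $\cK_3(F)$ is spanned by
symbols of units of $O'_Z$. Now apply Lemma~\ref{lem:BT} twice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat $n=3$. By a norm argument we may extend the constants to
$\Qbar$. So we have to show that a symbol $\{a,a',b\}$ as in Lemma~\ref{lem:gen}
is zero.

The divisors of $a,a',b$ consist of sections which avoid $Z$ or its preimage. Let
$\cS$ be the finite set of their images in $\PP^1_{\Zbar}$. Choose a section
disjoint from $Z$ and $\cS$, and take a new coordinate $x$ on $\PP^1_{\Zbar}$ in
which it is $\infty$. Then $\cS\subset\Zbar$. Up to units of $\Zbar$, the functions
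$a$ and $a'$ are products of powers of the $x-\alpha$ with $\alpha\in\cS$. By
Lemma~\ref{lem:U} it suffices to prove that
\begin{equation}\label{eq:goal}
\{x-\alpha,\,x-\beta,\,b\}=0\qquad(\alpha,\beta\in\cS).
\end{equation}

Put $O'=O'_{\cS\cup\infty}$. For a section $Q$ of $Y$, let $f_Q\in O'$ generate the
ideal of $Q$. Let $\alpha\in\cS$, and let each of $f,g$ be a unit of $O'$ or some
$f_Q$. We claim that
\begin{equation}\label{eq:N}
\{x-\alpha,f,g\}=0\quad
\text{if $f$ and $g$ have no common zero above $\alpha\cup\infty$.}
\end{equation}
Above a closed point of $\Sigma=\alpha\cup\infty$ there are two points of $Y$, and
neither function vanishes at both. So Lemma~\ref{lem:BT} applies. An element
$a_0\in O_\Sigma^\times$ is a unit of $\Zbar$ times a product of powers of
functions $x-\theta$ with $\theta-\alpha\in\Zbar^\times$. By \eqref{eq:St} and
Lemma~\ref{lem:U}, the product of $\{x-\alpha,a_0\}$ with $F^\times$ is zero. This
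proves \eqref{eq:N}.

Put $\langle Q,Q'\rangle_\alpha=\{x-\alpha,f_Q,f_{Q'}\}$. Let $Q,Q'$ be sections of
$Y$ which avoid the preimage of $\infty$, and let $\theta$ be the image of $Q$. On
factoring $x-\theta$ in $O'$, we see from \eqref{eq:N} that
$\{x-\alpha,x-\theta\}$ annihilates $O'^\times$, and that
\begin{equation}\label{eq:sum}
\{x-\alpha,x-\theta,f_{Q'}\}
=\langle Q,Q'\rangle_\alpha+\langle\bar Q,Q'\rangle_\alpha .
\end{equation}

Let $k$ be a number field over which $Y$, $x$ and the sections of $Y$ above $\cS$
are defined. Let $\fx$ be one of the finitely many closed points of $\PP^1_{\cO_k}$
through which two elements of $\cS$ pass, and let $\fp$ be the prime below it. Blow
up $Y$ at one point above $\fx$. Remove the strict transforms of the fibre at
$\fp$ and of the preimage of $\cS\cup\infty$. Rumely's theorem for the resulting
scheme gives a section $H_\fx$ of $Y$, with image $\eta_\fx\in\Zbar$, such that
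for $\beta\in\cS$:
\begin{enumerate}
\item $\eta_\fx-\beta$ generates $\fp\Zbar$ if $\beta$ passes through $\fx$, and it
is a unit otherwise;
\item $H_\fx$ meets at most one of the two sections of $Y$ above $\beta$.
\end{enumerate}
The section $\bar H_\fx$ has the same properties. Let $\alpha\ne\beta$ be in $\cS$
and let $f\in F^\times$. By (1), \eqref{eq:St} and Lemma~\ref{lem:U},
\begin{multline}\label{eq:split}
\{x-\alpha,x-\beta,f\}\\
=\sum_{\fx\in\alpha\cap\beta}\ord_\fp(\alpha-\beta)
\big(\{x-\alpha,x-\eta_\fx,f\}-\{x-\beta,x-\eta_\fx,f\}\big).
\end{multline}

We first take $f=f_H$, where $H$ is $H_\fy$ or $\bar H_\fy$. Every term on the
right vanishes, by \eqref{eq:sum} and \eqref{eq:N}. Indeed, if $\fx\ne\fy$, then
$\eta_\fx$ and $\eta_\fy$ have no common point on an element of $\cS$. If
$\fx=\fy$, then $\langle H,H\rangle_\alpha=0$, and $\bar H$ is disjoint from $H$.
So the left side vanishes, as it also does for $\alpha=\beta$. By \eqref{eq:sum},
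\[
\langle Q,H\rangle_\alpha+\langle\bar Q,H\rangle_\alpha=0
\]
for every section $Q$ above an element of $\cS$. One of the two terms is zero by
(2) and \eqref{eq:N}. Hence both are zero.

The function $b$ is a unit of $O'$ times a product of powers of the $f_Q$ for such
sections $Q$. So \eqref{eq:sum} gives $\{x-\alpha,x-\eta_\fx,b\}=0$ for all
$\alpha\in\cS$ and all $\fx$. Formula \eqref{eq:split} with $f=b$ now yields
\eqref{eq:goal}.
\end{proof}

\section{Some other curves}\label{sec:other}
The group $\cK_3$ of a curve over $\Qbar$ depends only on the isogeny class of its
Jacobian. This carries Theorem~\ref{thm:main} beyond double covers.

\begin{prop}\label{prop:other}
Let $C$ be a smooth projective connected curve over $\Qbar$. Suppose that each
simple factor of its Jacobian is isogenous to a factor of the Jacobian of a double
cover of $\PP^1$. Then $K_n^M(\Qbar(C))=0$ for $n\ge3$. The Bass--Tate conjecture
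holds for the function field of every model of $C$ over a number field.
\end{prop}
\begin{proof}
Put $F=\Qbar(C)$. Since $\cK_2(\Qbar)=0$, all elements of $\cK_3(F)$ are
unramified. Correspondences between curves, modulo rational equivalence, act on
unramified Milnor $K$-groups (\cite{Ro}). The fibres of the two projections act as
zero on $\cK_3$, because $\cK_3(\Qbar)=0$. So the action factors through
homomorphisms of Jacobians. By assumption, a non-zero multiple of the identity of
the Jacobian of $C$ factors through a product of Jacobians of double covers. Hence
$\cK_3(F)=0$ by Theorem~\ref{thm:main}. The last claim follows by a norm argument.

By the theorem of Rost and Voevodsky \cite{Vo}, the torsion subgroup of $K^M_3(F)$
is a quotient of $H^2_{\mathrm{et}}(F,\Q/\Z(3))$. This group is zero, as $F$ has
cohomological dimension one.
\end{proof}

\begin{rmk}\normalfont
The hypothesis holds if all simple factors have dimension at most two, since a
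simple abelian surface over $\Qbar$ is isogenous to the Jacobian of a curve of
genus two. We do not prove the conjecture for an arbitrary curve over a number
field. The degree two of $F/F_0$ is used twice: in Lemma~\ref{lem:BT}, and in
Lemma~\ref{lem:U}, where it attaches to every $b\in F^\times$ an equation
$P_b(x)=y^2$ with separated variables.
\end{rmk}

\end{document}
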